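# Realizing δ-rings over the sphere spectrum, and the strict units of flat ring spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** An $E_\infty$-ring that is flat over the $p$-complete sphere has a canonical Frobenius lift on $\pi_0$. We prove a converse. The free δ-ring and every smooth δ-ring lift to the sphere. At odd primes, so does every torsion-free δ-ring that is a local complete intersection; the lift is unique up to equivalence, and every δ-map out of it is realized. In particular, every smooth $\mathbb Z$-algebra lifts to the sphere spectrum. At every prime, we show that the strict units of an arbitrary flat $E_\infty$-ring form the discrete group of units killed by δ. It follows that the spherical group ring functor is fully faithful on all abelian groups.

## 1. Introduction

Sagave and Schlichtkrull [SS] study group completion and units of $E_\infty$-spaces, partly as foundations for Rognes's logarithmic structures. They exhibit $\mathrm{gl}_1$ as right adjoint to the spherical group ring. To use this adjunction one needs to know how much ordinary commutative algebra exists over the sphere. Which units of $\pi_0R$ come from maps $H\mathbb Z\to \mathrm{gl}_1R$? Which elements come from logarithmic charts $\mathbb N\to\Omega^\infty R$? Which rings and ring maps lift at all? We address these questions for flat $R$.

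Fix a prime $p$. A connective $p$-complete spectrum $M$ is *flat* if $M\otimes\mathbb F_p$ is discrete. Let $\mathcal C$ be the ∞-category of flat $E_\infty$-rings. For $R\in\mathcal C$, the ring $\pi_0R$ is $p$-complete and torsion-free. It has a natural Frobenius lift $\varphi(b)=b^p+p\delta(b)$, so it is a δ-ring. A *lift* of a δ-ring $A$ is an $R\in\mathcal C$ with an isomorphism of δ-rings $\pi_0R\cong A$.

### Previous results

- **Necessity.** The δ-structure comes from the Tate-valued Frobenius of Nikolaus–Scholze [NS]; see Carmeli–Nikolaus–Yuan [CNY, Proposition 2.41]. Szafarczyk [Sz] extended this obstruction to schemes. Unpublished work of Krause, reported in both papers, identifies such structures on torsion-free rings with $H_\infty$-structures on Moore spectra.
- **Existence.** The standard lifts are those of étale algebras [HA], Witt vectors of perfect rings [Ell, Example 5.2.7], their integral variants [An], and monoid algebras. The introduction of [CNY] asks which δ-rings lift, whether the free δ-ring lifts, and what the maps between lifts are, even for polynomial rings. These questions are listed as open in [Sz]. That paper also announces a δ-ring that does not lift to $\tau_{\le1}\mathbb S$.
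- **Strict units.** Carmeli [Ca] computed the strict units of the sphere and its completions. The paper [CNY] treats group rings of finitely generated abelian groups over spherical Witt vectors, by chromatic methods. It proves that $G\mapsto\mathbb S[G]$ is fully faithful on such groups. Lotenberg [Lo] proposes a chromatic approach to general mapping spaces in $\mathcal C$.

### New results

For $c\ge0$, a space is *$c$-connective* if it is nonempty and its $\pi_i$ are trivial for $i<c$. For a ring $A$, let $d(A)\ge 0$ be the projective dimension of the algebraic cotangent complex $\mathbb L_{(A/p)/\mathbb F_p}$.

Thus $d(A)=0$ if $A/p$ is a smooth algebra, a polynomial ring in any set of variables, or a power series ring in finitely many variables, over a perfect field. If $A/p$ is a local complete intersection of finite type over a perfect field, then $d(A)\le1$.

**Theorem A.** *Let $A$ be a $p$-complete torsion-free δ-ring, and put $d=d(A)$.*

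1. *If $d\le 2p-4$, then $A$ has a lift.*
2. *If $d\le 2p-5$, then the lift $R$ is unique up to equivalence. For every $R'\in\mathcal C$, all fibers of*
$$\mathrm{Map}_{E_\infty}(R,R')\longrightarrow \mathrm{Hom}_\delta(A,\pi_0R')$$
*are $(2p-5-d)$-connective.*

So for odd $p$, the functor $\pi_0$ is an **equivalence** from the homotopy category of flat $E_\infty$-rings with $d=0$ to the category of $p$-complete torsion-free δ-rings with $d=0$. For $p\ge5$ the same holds with $d\le1$. As a special case, for odd $p$ the homotopy classes of multiplicative $E_\infty$-maps $\mathbb N^r\to\Omega^\infty R'$ are exactly the $r$-tuples in $\pi_0R'$ killed by δ.

The main step concerns the free δ-ring $\mathbb Z\{x\}=\mathbb Z[x,\delta x,\delta^2x,\dots]$.

**Theorem B.** *At every prime, $\mathbb Z\{x\}^\wedge_p$ has a lift $\mathbb W$ such that, for all $R\in\mathcal C$, evaluation at $x$,*
$$\mathrm{Map}_{E_\infty}(\mathbb W,R)\longrightarrow\pi_0R,$$
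*has $(2p-4)$-connective fibers.*

For units the answer is exact, with no restriction on the prime or on singularities. Write $\mathbb G_m(R)=\mathrm{Map}(H\mathbb Z,\mathrm{gl}_1R)$ for the space of strict units.

**Theorem C.** *For every $p$ and every $R\in\mathcal C$, the space $\mathbb G_m(R)$ is discrete, and*
$$\mathbb G_m(R)\xrightarrow{\ \simeq\ }\{u\in(\pi_0R)^\times:\delta(u)=0\}.$$

An *integral lift* of a torsion-free ring $A$ is a connective $E_\infty$-ring $R$ with an equivalence $R\otimes\mathbb Z\simeq A$.

**Corollary D.**

1. *Every smooth $\mathbb Z$-algebra has an integral lift.*
2. *Let $A$ be a flat, finitely presented local complete intersection over $\mathbb Z[1/2]$. Equivalence classes of integral lifts of $A$ correspond bijectively to families of Frobenius lifts on the rings $A^\wedge_p$.*
3. *The functor $G\mapsto\mathbb S[G]$ from all abelian groups to $E_\infty$-rings is fully faithful.*

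Some hypothesis on singularities is necessary in Theorem A.

**Theorem E.** *For every odd $p$ there is a torsion-free δ-ring, finitely generated as a ring, whose $p$-completion has no lift.*

The connectivity in Theorem A is sharp for $d=0$ (Remark 3.4). At $p=2$ we do not settle uniqueness, or existence for singular complete intersections.

**Method.** The cotangent complex of $\mathbb S[t]$ is the symmetric power filtration of $H\mathbb Z$. The δ-map $\mathbb Z\{x\}\to\mathbb Z[t,t']$ sending $x$ to $t'-t$ predicts that $\mathbb W$ is built from one copy of $\mathrm{Sp}^{p^k}(\mathbb S)$ in each weight $p^k$. By the Segal conjecture, the duals of these infinite spectra are highly connective. This fact gives both the construction of $\mathbb W$ and its mapping property. The relation of this filtration to $\mathbb N$ appears in Arone–Lesh [AL]. Fung [Fu] used the filtration and the Segal conjecture to study strict units.

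## 2. Preliminaries

Outside §§5–6, spectra, tensor products and colimits are implicitly $p$-completed. Put $DX=\mathrm{map}(X,\mathbb S_p)$.

We use two standard facts throughout. Homology with $\mathbb F_p$ coefficients detects equivalences and connectivity of bounded-below $p$-complete spectra. It also commutes with products and sequential homotopy limits of uniformly bounded-below spectra.

The Segal conjecture for $V=\mathbb F_p^k$ [AGM] gives an equivalence
$$D(BV_+)\simeq\bigoplus_{U\subseteq V}\Sigma^\infty_+B(V/U),\tag{2.1}$$
compatible up to homotopy with the action of $GL(V)$. For $k=1$ it gives $\mathbb S_p\simeq\mathbb S_p^{tC_p}$ and $\pi_0D(BC_{p+})=\mathbb Z_p\cdot1\oplus\mathbb Z_p\cdot\tau$, where $\tau$ is the transfer.

**Lemma 2.1** (compare [Yu]). *Let $M$ be flat. Then $M\to M^{tC_p}$ is an equivalence. If $\pi_nDX$ is finitely generated over $\mathbb Z_p$, then*
$$\pi_nDX\otimes_{\mathbb Z_p}\pi_0M\cong\pi_n\mathrm{map}(X,M).$$

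*Proof.* Lifting a basis of $H_0(M;\mathbb F_p)$ shows that $M$ is a sum of spheres. Products of copies of $\mathbb S_p$ are flat too. Lifting a split injection on homology therefore makes $M$ a retract of such a product. Both assertions hold for $\mathbb S_p$, and they pass to these products and their retracts. ∎

For $R\in\mathcal C$, the Tate-valued Frobenius thus defines a natural $E_\infty$-endomorphism $\varphi:R\to R^{tC_p}\simeq R$. The total power operation on $b\in\pi_0R$ is
$$\mathrm{Pow}(b)=\varphi(b)-\delta(b)\tau\ \in\ \pi_0R^{hC_p}.\tag{2.2}$$
Indeed, the first coefficient is detected in $R^{tC_p}$, and restriction to the trivial group gives $b^p$. In the spherical monoid ring of a discrete monoid, $\varphi(m)=m^p$ for each monoid element $m$.

Let $\mathrm{Sp}^n$ be the $n$-th symmetric power of the sphere spectrum. Put $Z_k=\mathrm{Sp}^{p^k}$ and $Z_{-1}=0$. We use the following results of Dold–Thom, Nakaoka [Na] and Mitchell–Priddy [MP].

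- We have $\mathrm{Sp}^1=\mathbb S$ and $\mathrm{colim}_n\,\mathrm{Sp}^n=H\mathbb Z$. For $n\ge2$, the uncompleted quotient $\mathrm{Sp}^n/\mathrm{Sp}^{n-1}$ is 2-connective with finite homotopy groups. It is $p$-adically trivial unless $n$ is a power of $p$.
- We have $Z_k/Z_{k-1}=\Sigma^kL(k)$, where the bottom cell of $L(k)$ has dimension $2(p^k-1)-k$. Here $L(0)=\mathbb S$ and $L(1)=\Sigma^\infty B\Sigma_p$.
- The Steinberg summand $M(k)$ of $\Sigma^\infty_+B\mathbb F_p^k$ is $L(k)\oplus L(k-1)$, with $L(-1)=0$.

Put $c_k=2(p^k-k-1)$. This sequence is nondecreasing and tends to infinity, with $c_0=0$ and $c_1=2p-4$. The duals of Steinberg summands are known (see [Fu, §4]). We prove the statements we need.

**Proposition 2.2.**

1. *$DL(k)$ is connective of finite type and has the same mod $p$ Poincaré series as $M(k)$. For $k\ge1$ its bottom cell has dimension $2p^{k-1}-k-1$.*
2. *$DZ_k$ is $c_k$-connective.*
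3. *The attaching map $L(1)\to\mathbb S$ of $Z_1$ restricts on $\Sigma^\infty BC_p$ to a unit multiple of $\tau-p$. The restriction $DZ_1\to DZ_0$ is null.*

*Proof.* (1) The Steinberg module $\mathrm{St}_k$ of $GL_k(\mathbb F_p)$ is projective, absolutely irreducible and self-dual. Hence $H_*DM(k)$ has the Poincaré series of $\mathrm{Hom}_{GL(V)}(\mathrm{St}_k,H_*D(BV_+))$.

In (2.1), the terms with $\dim U=i$ are induced from the parabolic subgroup stabilizing $U$. Its unipotent radical and its factor $GL(U)$ act trivially on $B(V/U)$. The coinvariants of $\mathrm{St}_k$ under the unipotent radical are $\mathrm{St}_i\otimes\mathrm{St}_{k-i}$. The module $\mathrm{St}_i$ is trivial for $i\le1$ and is a nontrivial irreducible otherwise. So only $i=0,1$ contribute.

Writing $h$ for Poincaré series, we obtain
$$h(DL(k))+h(DL(k-1))=h(M(k))+h(M(k-1)).$$
Induction on $k$ proves (1).

(2) Margolis's theorem $\mathrm{map}(H\mathbb F_p,\mathbb S)=0$ [Ma] implies $DH\mathbb Z=0$. Hence
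$$DZ_k\simeq\Sigma D(H\mathbb Z/Z_k)=\lim_m\Sigma D(Z_m/Z_k).$$
The layers of this tower are $\Sigma^{1-j}DL(j)$ for $j>k$. By (1), the $j$-th layer is $c_{j-1}$-connective. This proves (2).

(3) The group $\pi_0D(\Sigma^\infty BC_p)=\mathbb Z_p(\tau-p)$ is fixed by $\mathbb F_p^\times$, so it equals $\pi_0DL(1)$. Since $\pi_{-1}DZ_1=0$, the attaching map generates it. By (2.1), there is a map $D(BC_{p+})\to\mathbb S_p$ that extracts the coefficient of $\tau$. Therefore $DZ_0\to DL(1)$ is split injective, and the map from its fiber $DZ_1$ is null. ∎

## 3. Lifting the free δ-ring

We work with $\mathbb N$-graded $E_\infty$-algebras $E=(E_n)$ over $\mathbb S_p$ or $\mathbb F_p$, and call $n$ the *weight*. Call $E$ *connected* if $E_0$ is the base ring.

Let $Q$ denote topological André–Quillen indecomposables of augmented algebras, the left adjoint of trivial square-zero extension. It preserves colimits, commutes with base change, and satisfies $Q\,\mathrm{Sym}(X)=X$. The augmentation ideal maps naturally to $QE$. For connective $E$, this map on $\pi_0$ is the usual $I\to I/I^2$.

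**Lemma 3.1.** *If a map $E\to E'$ of connected algebras is an equivalence in weights $<n$, then*
$$\mathrm{cofib}(E_n\to E'_n)\simeq\mathrm{cofib}\big((QE)_n\to(QE')_n\big).$$
*Consequently, a map inducing an equivalence on $Q$ in weights $<n$ is an equivalence in those weights.*

*Proof.* Let $I$ be the augmentation ideal and $\mathbb P$ the free nonunital algebra monad. Then $QE$ is the realization of $[q]\mapsto\mathbb P^qI$. The weight $n$ part of $\mathbb P^qI$ is $I_n$ plus terms depending only on smaller weights. The simplicial object of cofibers is therefore constant in weight $n$. The last assertion follows by induction on the weight. ∎

Let $S=\mathbb S_p[t]$ be the monoid ring of $\mathbb N$, with $t$ in weight 1. View $S\otimes S=\mathbb S_p[t,t']$ as an $S$-algebra augmented by multiplication. Its indecomposables over $S$ form the cotangent complex $\mathbb L_S$.

**Lemma 3.2.** *The weight $n$ part of $\mathbb L_S$ is $\mathrm{Sp}^n$, and $t$ acts by the standard inclusions.*

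*Proof.* Indecomposables are computed by stabilizing the augmentation ideals of iterated suspensions [BM]. The $m$-fold suspension of $S\otimes S$ is the tensor $S^m\otimes S$. It is the monoid ring of the iterated bar construction
$$B^m\mathbb N=\coprod_n\mathrm{Sp}^n(S^m),$$
formed relative to the copy of $\mathbb N$ at the base point. Explicitly, for a simplicial set $X$ this monoid is the realization of the degreewise free commutative monoid on $X$. The weight $n$ augmentation ideal is $\Sigma^\infty\mathrm{Sp}^n(S^m)$, and $t$ adds the base point. Desuspend $m$ times and take the colimit. ∎

Put $u=t'-t$ and $T=\mathbb S_p\times_S(S\otimes S)$. This is a connected flat graded algebra with
$$\pi_0T=\mathbb Z_p\oplus u\,\mathbb Z_p[t,u].$$
Any map of connected algebras $E\to T$ gives a map
$$\theta:QE\to QT\to\mathbb L_S .$$
On $\pi_0$ in weight $n$, the map $\theta$ extracts the coefficient of $t^{n-1}u$. We use the same notation over $\mathbb F_p$, and put $\bar T=T\otimes\mathbb F_p$.

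**Lemma 3.3.** *Let $P_k$ be the discrete algebra $\mathbb F_p[y_0,\dots,y_k]$, with $y_i$ of weight $p^i$. Suppose a graded map $P_k\to\bar T$ satisfies*
$$y_i\longmapsto a_it^{p^i-1}u\pmod{u^2},\qquad a_i\ne0 .$$
*Then $QP_k$ vanishes in weights that are not powers of $p$, and $\theta$ is an equivalence in weights $1,p,\dots,p^k$.*

*Proof.* Put $q_m=Q(\mathbb F_p[u])_m$. As an augmented $\mathbb F_p[t]$-algebra, $\mathbb F_p[t,t']$ is $\mathbb F_p[t]\otimes\mathbb F_p[u]$. Hence
$$\mathbb L_S\otimes\mathbb F_p=\mathbb F_p[t]\otimes Q(\mathbb F_p[u]).$$
By Lemma 3.2, $q_m=(\mathrm{Sp}^m/\mathrm{Sp}^{m-1})\otimes\mathbb F_p$, which vanishes unless $m$ is a power of $p$. Since $QP_k=\bigoplus_iQ(\mathbb F_p[y_i])$, the first assertion follows.

Filter $P_k$ by powers of its augmentation ideal, and $\mathbb F_p[t,u]$ by powers of $u$. The given map is filtered. Indecomposables commute with taking the associated graded and with forgetting the filtration, since both functors are symmetric monoidal and preserve colimits. Both filtrations come from gradings, so the induced filtrations are finite in each weight.

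Fix a weight $p^l$ with $l\le k$. On both sides, the nonzero graded pieces lie in filtrations $p^j$ for $0\le j\le l$. There $\mathrm{gr}\,\theta$ is the map
$$q_{p^j}\longrightarrow t^{p^l-p^j}q_{p^j}$$
induced by $y_{l-j}\mapsto a_{l-j}t^{p^{l-j}-1}u$. Setting $t=1$ identifies the target with $q_{p^j}$. It also turns this substitution into an isomorphism $\mathbb F_p[y_{l-j}]\cong\mathbb F_p[u]$. So $\mathrm{gr}\,\theta$ is an equivalence. ∎

### Proof of Theorem B

For a map $\alpha:X\to E_n$, write $E/\!/\alpha=E\otimes_{\mathrm{Sym}(X)}\mathbb S_p$, with $X$ in weight $n$. This algebra agrees with $E$ below weight $n$, and is $\mathrm{cofib}(\alpha)$ in weight $n$.

We construct connected graded algebras $\mathbb W_k$ with compatible maps to $T$ such that:

- **(a)** $\mathbb W_0=\mathrm{Sym}(\mathbb S_px)$, with $x$ of weight 1 mapping to $u$. For $k\ge1$, $\mathbb W_k=\mathbb W_{k-1}/\!/\alpha_k$ for some $\alpha_k:\Sigma^{-1}Z_k\to(\mathbb W_{k-1})_{p^k}$.
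- **(b)** $\theta:Q\mathbb W_k\to\mathbb L_S$ is an equivalence in weights $1,p,\dots,p^k$.

By (a), $Q\mathbb W_k$ vanishes in all other weights. Condition (b) holds for $k=0$.

**Step 1.** We show that (a) and (b) imply:

- **(c)** $\mathbb W_k$ is connective, $\pi_0\mathbb W_k=\mathbb Z_p[y_0,\dots,y_k]$, and the truncation map $\mathbb W_k\otimes\mathbb F_p\to P_k$ is an equivalence in weights $<p^{k+1}$.

The map $\alpha_k$ is null on the bottom cell $S^{-1}$, because its target is connective by induction. Coning off this cell freely adjoins a generator $y_k$ in degree 0. The remaining part $\Sigma^{-1}(Z_k/\mathbb S)$ is 1-connective, so coning it off does not change $\pi_0$. This proves the first two claims.

Since $\bar T$ is discrete, $\mathbb W_k\otimes\mathbb F_p\to\bar T$ factors through $P_k$. By (b), the map $P_k\to\bar T$ satisfies the hypothesis of Lemma 3.3. Hence $Q(\mathbb W_k\otimes\mathbb F_p)\to QP_k$ is an equivalence in weights $1,p,\dots,p^k$. Both sides vanish in the other weights below $p^{k+1}$. Lemma 3.1 now gives (c).

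**Step 2: the inductive construction.** Let $k\ge1$, $n=p^k$ and $E=\mathbb W_{k-1}$. Since $(QE)_n=0$, the map $T_n\to(\mathbb L_S)_n=Z_k$ extends canonically over the cofiber of $E_n\to T_n$. Call the extension
$$\pi:T_n/E_n\longrightarrow Z_k ,$$
and let $K$ be its fiber.

Factor $E\otimes\mathbb F_p\to P_{k-1}\to\bar T$ through $P_k$ by sending the new variable to $t^{n-1}u$. By (c), the map $E\otimes\mathbb F_p\to P_k$ is an equivalence in weights $<n$. Lemmas 3.1 and 3.3 show that the composite
$$(P_k)_n/(E_n\otimes\mathbb F_p)\longrightarrow(T_n/E_n)\otimes\mathbb F_p\xrightarrow{\ \pi\ }Z_k\otimes\mathbb F_p$$
is an equivalence. Therefore
$$K\otimes\mathbb F_p\simeq\mathrm{cofib}\big((P_k)_n\to\bar T_n\big).$$
This is the cofiber of a map of finite-dimensional vector spaces. So $K$ has finitely many cells, all of dimension 0 or 1.

By Proposition 2.2(2), $\mathrm{map}(Z_k,K)$ is connective. Thus $[Z_k,\Sigma K]=0$, and $\pi$ has a section $\sigma$. Define $\alpha_k$ to be the composite
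$$\Sigma^{-1}Z_k\xrightarrow{\ \sigma\ }\Sigma^{-1}(T_n/E_n)\longrightarrow E_n .$$
It comes with a nullhomotopy in $T_n$, which extends $E\to T$ over $\mathbb W_k=E/\!/\alpha_k$. In weight $n$, the resulting map $\theta$ is $\pi\sigma=\mathrm{id}$. This proves (b).

**Step 3: the δ-structure.** Let $\mathbb W=\mathrm{colim}_k\mathbb W_k$, with the grading forgotten. By (c), it is flat and $\pi_0\mathbb W=\mathbb Z_p[y_0,y_1,\dots]^\wedge_p$. By (2.2), δ multiplies the weight of a homogeneous element by $p$.

In $\mathbb Z_p[t,u]$ we have $\varphi(u)=(t+u)^p-t^p\equiv pt^{p-1}u\pmod{u^2}$. Hence
$$f\equiv t^{m-1}u\pmod{u^2}\quad\Longrightarrow\quad\delta(f)\equiv t^{pm-1}u\pmod{u^2}.$$
So $\theta(\delta^kx)$ is a generator. It follows that $\delta^kx$ is a unit multiple of $y_k$ modulo decomposables. Thus $\mathbb Z\{x\}^\wedge_p\to\pi_0\mathbb W$ is an isomorphism.

**Step 4: the mapping property.** Let $R\in\mathcal C$. The map $\mathrm{Map}(\mathbb W_0,R)=\Omega^\infty R\to\pi_0R$ has $(2p-3)$-connective fibers. For $k\ge1$ there is a fiber sequence
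$$\mathrm{Map}(\mathbb W_k,R)\to\mathrm{Map}(\mathbb W_{k-1},R)\to\Omega^\infty\Sigma\,\mathrm{map}(Z_k,R).$$
The base is $(c_k+1)$-connective, by Lemma 2.1 and Proposition 2.2. So all fibers of the first map are $c_k$-connective. Since $c_k\ge2p-4$ and $c_k\to\infty$, passing to the limit proves the theorem. ∎

**Remark 3.4.** Let $R_\epsilon=\mathbb S_p\oplus\mathbb S_p\epsilon$ be the trivial square-zero extension. The map $\mathrm{Map}(S,R_\epsilon)\to\mathrm{Map}(S,\mathbb S_p)$ has a section. Its fiber over $t\mapsto0$ is $\Omega^\infty D(QS)=\Omega^\infty\prod_k\Sigma^{-k}DL(k)$. For odd $p$, the factor with $k=2$ has nonzero $\pi_{2p-5}$. Hence the connectivity in Theorem A(2) is sharp for $d=0$.

## 4. Proof of Theorem A

Put $\bar A=A/p$ and $n=d+1$. We use free simplicial δ-rings, built by attaching cells in the usual way. They are degreewise polynomial rings, so they also compute ordinary cotangent complexes.

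**Lemma 4.1.** *There is a free simplicial δ-ring $P_\bullet$, with cells only in dimensions $\le n$, and a surjective δ-map $P_\bullet\to A$, such that $\bar P=|P_\bullet/p|$ satisfies $\bar A\otimes_{\bar P}\bar A\simeq\bar A$. The tensor product is derived.*

*Proof.* Let $\Lambda=\bar A[\Delta]$ be the twisted polynomial ring with $\Delta a=a^p\Delta$. For a free δ-ring $F$ over $A$, the operator $d\varphi/p$ makes $\bar A\otimes_F\Omega_F$ a left Λ-module, naturally in $F$:
$$\Delta(a\,df)=a^p\big(f^{p-1}df+d\delta f\big).$$
By triangularity, this module is free on the differentials of the δ-generators.

For a free Λ-module $N$ and any Λ-module $M$, the sequence
$$0\to\mathrm{Hom}_\Lambda(N,M)\to\mathrm{Hom}_{\bar A}(N,M)\xrightarrow{f\mapsto f\Delta-\Delta f}\mathrm{Hom}_{\bar A}(N,\mathrm{Frob}_*M)\to0$$
is exact. Surjectivity follows by recursion along the $\bar A$-basis $\{\Delta^ie\}$.

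A free simplicial δ-resolution of $A$ represents $\mathbb L_{\bar A/\mathbb F_p}$ by a complex of free Λ-modules, with one basis element for each cell. The exact sequence shows that this complex has projective dimension at most $n$ over Λ.

Let $F_\bullet$ be the $(n-1)$-skeleton of the resolution, and put $\bar F=|F_\bullet/p|$. Then $\mathbb L_{\bar A/\bar F}$ is $n$-connective and has projective dimension at most $n$ over Λ. It is therefore $\Pi[n]$ for a projective Λ-module $\Pi$. Attaching trivial $(n-1)$-cells to $F_\bullet$ adds a free summand to $\Pi$. By the Eilenberg swindle, we may assume that $\Pi$ is free.

By the Hurewicz theorem for the cotangent complex [SAG, §25.3.6], the group $\pi_{n-1}\mathrm{fib}(F_\bullet\to A)$ surjects onto $\Pi$. Lift a Λ-basis of $\Pi$, and attach δ-cells of dimension $n$ along the lifts. The result $P_\bullet\to A$ has $\mathbb L_{\bar A/\bar P}=0$, by the transitivity triangle.

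The map of simplicial rings $\bar A\to\bar A\otimes_{\bar P}\bar A$ is an isomorphism on $\pi_0$ and has zero cotangent complex. By the same Hurewicz theorem, it is an equivalence. ∎

Induction up the Postnikov tower gives the following consequence.

> **(∗)** If $N$ is a connective $\bar P$-module whose homotopy groups are $\bar A$-modules, then $N\to\bar A\otimes_{\bar P}N$ is an equivalence.

**Lifting the presentation.** Assume $d\le2p-4$. Let $\mathcal J$ be the poset of nonempty subsets of $\{0,\dots,n\}$, ordered by reverse inclusion. Its nerve has dimension $n$. Restricting $P_\bullet$ gives a diagram $J\mapsto P_J=P_{|J|-1}$ on $\mathcal J$.

Since $P_\bullet$ is free and $n$-skeletal, its realization is its homotopy colimit over $\Delta^{\mathrm{op}}_{\le n}$, formed in simplicial commutative rings. By cofinality [HA, Lemma 1.2.4.17], this is its homotopy colimit over $\mathcal J$.

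Lift each $(P_J)^\wedge_p$ to a tensor product $\tilde P_J$ of copies of $\mathbb W$, one for each δ-generator. By Theorem B, the map
$$\mathrm{Map}(\tilde P_J,R')\to\mathrm{Hom}_\delta(P_J,\pi_0R')\tag{4.1}$$
has $(2p-4)$-connective fibers for all $R'\in\mathcal C$.

Now lift the diagram over successive skeleta of the nerve of $\mathcal J$. Lifting an edge means choosing a point in a fiber of (4.1). Lifting an $m$-simplex for $m\ge2$ means filling an $(m-2)$-sphere in such a fiber. This is possible because $m-2\le d-1<2p-4$.

Let $E=\mathrm{colim}_{\mathcal J}\tilde P_J$, formed in $E_\infty$-rings. It is connective, and it has a map $E\to A$ that is surjective on $\pi_0$. The functor from simplicial commutative $\mathbb F_p$-algebras to $E_\infty$-$\mathbb F_p$-algebras preserves homotopy colimits, so $E\otimes\mathbb F_p\simeq\bar P$.

**Completion.** As in the construction of spherical Witt vectors in [NY], complete $E$ along its map to $A$:
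$$R=\mathrm{Tot}\big(A^{\otimes_E(\bullet+1)}\big).$$
Let $I=\mathrm{fib}(E\to A)$, which is connective. The partial totalizations are the cofibers of the maps $I^{\otimes_Em}\to E$, so they are connective. Hence $R\otimes\mathbb F_p$ is the totalization of the Amitsur complex of $\bar P\to A\otimes_{\mathbb S}\mathbb F_p$.

By (∗), this cosimplicial object is unchanged by base change to $\bar A$. After that base change, the ring map has a retraction, given by truncation to $\pi_0$. Its Amitsur complex is then split. Therefore
$$R\otimes\mathbb F_p\simeq\bar A$$
as $\bar P$-algebras. So $R$ is flat and $\pi_0R\to A$ is an isomorphism. It respects δ, because $(P_0)^\wedge_p$ surjects compatibly onto both rings by δ-maps. This proves (1).

**Mapping spaces.** Assume $d\le2p-5$. Lemma 4.1 gives $R\otimes_ER\simeq R$, as can be checked on homology. Thus $\mathrm{Map}(R,R')$ is the union of the components of $\mathrm{Map}(E,R')$ for which $R'\to R'\otimes_ER$ is an equivalence. For $R'\in\mathcal C$, property (∗) shows that these are exactly the maps whose effect on $\pi_0$ factors through $A$.

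Since $\mathrm{Map}(E,R')=\lim_{J}\mathrm{Map}(\tilde P_J,R')$, the fiber over a δ-map $A\to\pi_0R'$ is the limit of the corresponding fibers of (4.1). A limit of $(2p-4)$-connective spaces over a poset of dimension $n\le 2p-4$ is $(2p-4-n)$-connective. This is the asserted bound for the lift $R$ just constructed.

Finally, let $R'$ be any lift of $A$. The identity of $A$ is realized by a map $R\to R'$, which is an equivalence on homology. This proves uniqueness, and hence the bound for every lift. ∎

## 5. Strict units

In this section $Z_k$ and $\mathrm{gl}_1R$ are not completed. For $R\in\mathcal C$, the spectrum $\mathrm{sl}_1R=\tau_{\ge1}\mathrm{gl}_1R$ is $p$-complete.

For a $p$-complete spectrum $X$, put
$$U_i^k=\pi_i\mathrm{map}(Z_k,X),\qquad C_n^k=\pi_n\mathrm{map}(L(k),X).$$
There are exact sequences
$$U^{k-1}_{i+1}\to C^k_{i+k}\to U_i^k\to U_i^{k-1}\to C^k_{i+k-1}.\tag{5.1}$$
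The composites $C_n^k\to U^k_{n-k}\to C_n^{k+1}$ make $C_n^\bullet$ a cochain complex. We use two observations.

- **(I)** Suppose the restrictions $U_i^{k+1}\to U_i^k$ vanish for all $k$ and all $i\ge i_0$. Then $C_n^\bullet$ is exact at $C_n^k$ whenever $n-k\ge i_0$. Indeed, the image of a cocycle in $U^k_{n-k}$ is a restriction, so it is zero. The cocycle therefore comes from $U^{k-1}_{n-k+1}$, and $C_n^{k-1}$ surjects onto that group.
- **(II)** The restriction $\mathrm{map}(Z_{k+1},X)\to\mathrm{map}(Z_k,X)$ factors through $\mathrm{map}(Z_k,r)$, where $r:\mathrm{map}(Z_1,X)\to X$ is restriction to the bottom cell. This holds for every spectrum $X$. It follows from the pairing $Z_1\otimes Z_k\to Z_{k+1}$ of symmetric powers, which extends the inclusion of $Z_k$.

For $n\ge1$, write $C_n^\bullet(R)$ for the complex associated with $X=\mathrm{sl}_1R$. We will show that it is exact for every $R$. Theorem B lets us reduce this to a few test rings.

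**Lemma 5.1.** *Let $G,G'$ be finite abelian $p$-groups. The additive maps $G\otimes\pi_0R\to G'\otimes\pi_0R$ that are natural in $R\in\mathcal C$ correspond bijectively to the $\mathbb Z[\varphi]$-linear maps $G[\varphi]\to G'[\varphi]$.*

*Proof.* By presenting $G$, it suffices to identify the natural additive maps $\pi_0R\to G'\otimes\pi_0R$ with $G'[\varphi]$. By Theorem B, such a map is evaluation of the δ-polynomial $f\in G'\otimes\mathbb Z\{x\}$ that it assigns to $x\in\pi_0\mathbb W$. Testing on $\mathbb W\otimes\mathbb W$ gives $f(x+y)=f(x)+f(y)$.

For $G'=\mathbb F_p$, this says that $f$ is a homomorphism from the Witt group scheme $W=\mathrm{Spec}\,\mathbb F_p\{x\}$ to $\mathbb G_a$ [Jo]. It kills $p=VF$. Since $F$ is faithfully flat, it kills $V$, and so factors through $W/VW=\mathbb G_a$. Thus $f$ is uniquely a linear combination of the elements $x^{p^i}=\varphi^ix$.

The general case follows by induction on $|G'|$. The additive δ-polynomials form a left exact functor of $G'$, and $G'[\varphi]$ is an exact functor of $G'$. ∎

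**Proposition 5.2.** *For $n\ge1$ and $R\in\mathcal C$, the complex $C_n^\bullet(R)$ is exact. Moreover, $C_n^k(R)=0$ whenever $\pi_nDL(k)=0$.*

*Proof.* Translation from 1 to 0 in $\Omega^\infty R$ gives natural $GL(V)$-equivariant isomorphisms
$$\pi_n\mathrm{map}(BV_+,\mathrm{sl}_1R)\cong\pi_n\mathrm{map}(BV_+,R).$$
Apply the Steinberg idempotent and Lemma 2.1. We get
$$C_n^k(R)\oplus C_n^{k-1}(R)\cong\pi_nDM(k)\otimes\pi_0R,$$
where $\pi_nDM(k)$ is a finite $p$-group.

Apply Lemma 5.1 to the projections onto these summands and to the differentials. This yields a complex $N^\bullet$ of $\mathbb Z[\varphi]$-modules, independent of $R$, such that
$$C_n^\bullet(R)=N^\bullet\otimes_{\mathbb Z[\varphi]}\pi_0R,\qquad N^k\oplus N^{k-1}\cong(\pi_nDM(k))[\varphi].\tag{5.2}$$

*First test: dual numbers.* For $R_\epsilon$ as in Remark 3.4, we have $\varphi(\epsilon)=0$ and $\mathrm{gl}_1R_\epsilon\simeq\mathrm{gl}_1\mathbb S_p\oplus\mathbb S_p$. Hence
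$$N^\bullet/\varphi=\pi_nDL(\bullet).$$
This complex is exact, by (I), (II) and Proposition 2.2(3), applied to $X=\mathbb S_p$.

If $\pi_nDL(k)=0$, then $N^k=\bigcap_i\varphi^iN^k=0$ by (5.2). This proves the second assertion. By Proposition 2.2(1), it follows that
$$N^k=0\ \text{ for }k>n,\quad\text{except possibly when }(p,n,k)=(2,1,2).\tag{5.3}$$

*Second test: unramified rings.* Let $R$ be a lift of $W(\mathbb F_{p^m})$. By the normal basis theorem, $C_n^\bullet(R)=N^\bullet/(\varphi^m-1)$. We refine an observation used in [Ca, CNY], that Frobenius acts on strict units as multiplication by $p$.

Put $Y=\mathrm{gl}_1R$. On suspension spectra, the Tate diagonal is induced by the diagonal of spaces, compatibly with products [NS, Lemma IV.3.1]. Therefore $\mathrm{gl}_1(\varphi)$ is the composite
$$Y\xrightarrow{\ \tau^*\ }\tau_{\ge0}\mathrm{map}(BC_{p+},Y)=\mathrm{gl}_1(R^{hC_p})\to\mathrm{gl}_1(R^{tC_p})\simeq Y.$$
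Replacing the transfer $\tau$ by the collapse map $1$ gives the identity of $Y$.

By Proposition 2.2(3), $\tau-p$ becomes null in $Z_1$. So $(\varphi-p)\circ r$ is null on $\tau_{\ge0}\mathrm{map}(Z_1,Y)$. For $i\ge0$, the group $U_i^k=\pi_i\mathrm{map}(Z_k,\mathrm{sl}_1R)$ injects into $\pi_i\mathrm{map}(Z_k,Y)$. By (II), $\varphi-p$ therefore kills the image of $U_i^{k+1}\to U_i^k$.

By (5.1), $U_i^k$ is a finite $p$-group for $i\ge0$. Since $\varphi$ is an automorphism of $R$, the operator $\varphi-p$ is invertible on this group. The restrictions thus vanish for $i\ge0$, and (I) gives exactness at $C_n^k(R)$ for $k\le n$.

By (5.3), at most one position remains. Induction on $k$ in (5.2) gives
$$|N^k/(\varphi^m-1)|=|N^k/\varphi|^m .$$
The alternating product of these orders is 1, by the first test. So the complex is exact at the remaining position too.

*Conclusion.* The elements $\varphi$ and $\varphi^m-1$ act injectively on each $N^k$. By the two tests, they act bijectively on $H^*(N^\bullet)$. This cohomology is a finitely generated $p$-power torsion $\mathbb Z[\varphi]$-module. Every maximal ideal of $\mathbb F_p[\varphi]$ contains $\varphi$ or some $\varphi^m-1$. By Nakayama's lemma, $N^\bullet$ is exact.

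For any $R\in\mathcal C$, the group $\pi_0R$ is torsion-free. So (5.2) gives $\mathrm{Tor}^{\mathbb Z[\varphi]}_{>0}(N^k,\pi_0R)=0$. The bounded exact complex $N^\bullet$ therefore stays exact after tensoring with $\pi_0R$. ∎

### Proof of Theorem C

Put $B=\pi_0R$. The fiber of $\mathbb G_m(R)\to B^\times$ over 1 is $\mathrm{Map}(H\mathbb Z,\mathrm{sl}_1R)$. We first show that it is contractible.

Fix $i\ge0$. By (5.1) and Propositions 2.2(1) and 5.2, the tower $(U_i^k)_k$ is eventually constant. Hence $\pi_i$ of the fiber is $\lim_kU_i^k$. Let $(\gamma_k)$ lie in this limit, and suppose $\gamma_{k-1}=0$. Then $\gamma_k$ comes from an element of $C^k_{i+k}$. This element is a cocycle, because $\gamma_k$ extends to $\gamma_{k+1}$. By Proposition 5.2 it is a coboundary, so $\gamma_k=0$. (For $i=k=0$, use $\pi_0\mathrm{sl}_1R=0$.) By induction, all $\gamma_k$ vanish.

It remains to decide which maps $u:\mathbb S\to\mathrm{gl}_1R$ extend over all $Z_k$. For $k\ge 1$, the prime-to-$p$ part of $Z_k/Z_{k-1}$ gives no obstruction: it is 2-connective, and its mapping spectrum into $\mathrm{sl}_1R$ is zero.

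By Proposition 2.2(3), $u$ extends over $Z_1$ exactly when $u\circ(\tau-p)=0$. This says that $\mathrm{Pow}(u)=u^p$ in $\pi_0R^{hC_p}$. By (2.2), it is equivalent to $\delta(u)=0$.

For $k\ge2$, the obstruction to extending from $Z_{k-1}$ to $Z_k$ lies in $C^k_{k-1}(R)$. By (5.3), this group vanishes unless $p=k=2$. In that case $C_1^1(R)\to C_1^2(R)$ is surjective, by exactness and $C_1^3(R)=0$. We can then change the extension over $Z_1$ to remove the obstruction. So every unit with $\delta(u)=0$ extends over $H\mathbb Z$. ∎

## 6. Proof of Corollary D

Let $R$ be an integral lift of a torsion-free ring $A$. Then $\pi_nR=A\otimes\pi_n\mathbb S$. Since $\pi_n\mathbb S$ is finite for $n>0$, we have
$$R\simeq A\times_{\prod_pA^\wedge_p}\prod_pR^\wedge_p .\tag{6.1}$$
Conversely, suppose we are given a flat $p$-complete $E_\infty$-ring with $\pi_0=A^\wedge_p$ for each $p$. The pullback (6.1) then has homotopy groups $A\otimes\pi_n\mathbb S$. It is thus an integral lift with the given completions.

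The completions of a smooth algebra admit Frobenius lifts, by formal smoothness. So (1) and (2) follow from Theorem A.

For (3), let $H$ be an abelian group. By (6.1) and Theorem C, $\mathbb G_m(\mathbb S[H])$ is the discrete group of units $u=\sum a_hh$ in $\mathbb Z[H]$ satisfying $u^p=\sum a_hh^p$ for every prime $p$.

For each character $\chi:H\to S^1$, this gives $|\chi(u)|^p\le\sum|a_h|$ for all $p$. Hence $|\chi(u)|\le1$. Parseval's identity gives $\sum a_h^2\le1$, so $u=\pm h$. The condition at $p=2$ excludes the minus sign. Thus $\mathbb G_m(\mathbb S[H])=H$.

Finally, the units adjunction [SS] gives
$$\mathrm{Map}_{E_\infty}(\mathbb S[G],\mathbb S[H])\simeq\mathrm{Map}_{\mathbb Z\text{-mod}}\big(G,\ \tau_{\ge0}\mathrm{map}(H\mathbb Z,\mathrm{gl}_1\mathbb S[H])\big)=\mathrm{Hom}(G,H).\qquad∎$$

## 7. Proof of Theorem E

Let $p$ be odd, and let $G=\mathbb Z^2$, written multiplicatively. Form the square-zero extension
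$$A_0=\mathbb Z[G]\oplus\big(\mathbb Z\,a\oplus\mathbb Z[G/G^p]\,b\big),$$
where $G$ acts trivially on $a$. The formulas
$$\varphi(g)=g^p,\qquad\varphi(a)=pb,\qquad\varphi(b)=0$$
define a Frobenius lift. Suppose that $A=(A_0)^\wedge_p$ has a lift $R$.

Theorem C gives a map $\mathbb S_p[G]\to R$ realizing the inclusion of $G$. Put $E=R\otimes_{\mathbb S_p[G]}\mathbb S_p$. Its $\mathbb Z_p$-homology is $H_*(G;A)$, which is finite free and lies in degrees $0,1,2$. Since $\pi_1\mathbb S_p=0$, the spectrum $E$ is a finite sum of spheres. So $E\simeq E^{tC_p}$, and $E$ has a Frobenius endomorphism $\varphi$.

By naturality on the pushout square, $\varphi$ acts on $H_*(G;A)$ through $g\mapsto g^p$ and the Frobenius lift of $A$. On the summand $H_2(G;\mathbb Z_pa)$, it is $p$ times the Shapiro isomorphism
$$H_2(G;\mathbb Z_p)\cong H_2(G^p;\mathbb Z_p)\cong H_2(G;\mathbb Z_p[G/G^p]\,b).$$
Hence there are maps $x:S^2\to E$ and $f:E\to S^2$ such that $f\varphi x$ has degree $p$.

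We rule this out by a classical $K$-theory argument on equivariant degrees. Let $\rho$ be the reduced complex regular representation of $C_p$. The composite
$$(S^2)^{\otimes p}\xrightarrow{x^{\otimes p}}E^{\otimes p}\to E\xrightarrow{f}S^2$$
desuspends to a Borel $C_p$-map $\gamma:S^\rho\to\mathbb S_p$. Its restriction to $S^0$ has underlying degree 0. By naturality of the Tate diagonal, this restriction has image $p$ in $\pi_0\mathbb S_p^{tC_p}$. It therefore equals $p-\tau$.

Pass to $p$-adic $K$-theory, where $K^0(BC_p)=\mathbb Z_p[z]/(z^p-1)$. Write $\gamma^*(1)$ as $\xi$ times the Thom class. Restricting to $S^0$ gives
$$p-\sum_{i=0}^{p-1}z^i=\xi\prod_{i=1}^{p-1}(1-z^i).$$
Evaluating at a primitive $p$-th root of unity $\zeta$ gives $\xi(\zeta)=1$. But the underlying map of $\gamma$ lies in the torsion group $\pi_{2p-2}\mathbb S_p$, so $\xi(1)=0$. This contradicts $\xi(\zeta)\equiv\xi(1)\pmod{1-\zeta}$. ∎
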